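\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\xbm}{(X,{\mathcal B},\mu)}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Cor}[thm]{Corollary}

\begin{document}
\title[Approximate transitivity and countable Lebesgue spectrum]
{Approximate transitivity, centralizers and countable Lebesgue spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an automorphism with a non-trivial centralizer is not
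approximately transitive (AT) as soon as the spectral measure of some bounded
function has a bounded non-zero density on some arc. This removes from the
criterion of El Abdalaoui and Lema\'nczyk both the flatness assumption and the
relation between the function and the commuting automorphism. We then show
that neither of the two boundedness assumptions can be dropped: there is an AT
automorphism with countable Lebesgue spectrum. Among the applications of the
criterion, no Heisenberg nil-rotation is AT, and neither is any Gaussian system
whose covariances belong to some $\ell^p$, $p<\infty$.

\medskip
\noindent{\em AMS Subject Classifications} (2020): 37A30, 37A05, 37A25.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the restrictions that {\em approximate
transitivity} places on the absolutely continuous spectrum of a dynamical
system. The notion goes back to Connes and Woods \cite{CW}, who used it to
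characterize ITPFI factors. Let $T$ be an automorphism of a standard
probability Borel space $\xbm$. For $f\in L^1_+(\mu)$ let $K_T(f)$ be the cone
of finite sums $\sum_k\lambda_kf\circ T^k$ with $\lambda_k\geq0$. One says that
$T$ is AT if, given $f_1,\ldots,f_l\in L^1_+(\mu)$ and $\vep>0$, one can find
$f\in L^1_+(\mu)$ with
\[
\dist_{L^1}(f_j,K_T(f))<\vep,\qquad 1\leq j\leq l.
\]

AT automorphisms are ergodic and of zero entropy \cite{CW}, and they include
all systems of funny rank one. If $L^1$ is replaced by $L^2$ in the definition,
the spectrum has to be simple, by a theorem of Hawkins and Robinson \cite{HR}.
Whether the AT property itself forces simple spectrum has been asked many
times, see \cite{DQ}, \cite{AL1}, \cite{AL2}, \cite{Da}.

The first non-AT systems of zero entropy were found by Dooley and Quas
\cite{DQ}. El Abdalaoui and Lema\'nczyk \cite{AL1} turned their argument into
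the following criterion. Suppose that an element $S$ of the centralizer $C(T)$
exchanges the atoms of a partition $\{P_0,P_1\}$, and that the spectral measure
$\sigma$ of $\chi_{P_0}-\chi_{P_1}$ satisfies
\begin{equation}\label{sbh}
\limsup_{k\to\infty}\ \sup_{n_1<\cdots<n_k,\ \pm}\ \frac1k
\int\Big|\sum_{j=1}^k\pm e^{2\pi in_j\theta}\Big|^2d\sigma(\theta)\leq C,
\end{equation}
where $C=1+\vep_0$ is an explicit constant less than $1.2$ (such a $\sigma$ is
called an SBH measure). Then $T$ is not AT. In \cite{AL2} the criterion appears
with any $C<2$. Munteanu \cite{Mu} used symmetries of higher order to show that
Furstenberg's skew product fails even the weaker properties AT$(n)$. Since all
the examples in \cite{AL1} have a Lebesgue component, it is asked there whether
the AT property implies singularity of the spectrum.

We first extend the criterion (Theorem~\ref{noat}): {\em if $C(T)$ is not
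reduced to the powers of $T$, and the spectral measure of some bounded function
has a bounded non-zero density on some arc, then $T$ is not AT.} Thus no
numerical threshold remains, the condition is local on the circle, and the
commuting automorphism need not be related to the function. For rank one
transformations such an incompatibility follows from King's weak closure
theorem \cite{Ki}. In \cite{AL1} flatness of the density is often obtained by
passing to a power or to a Cartesian product. We can now treat the systems
themselves: Helson--Parry extensions, nil-rotations, smooth cocycles of
non-zero degree, Gaussian systems and Gaussian cocycles.

One might then expect that the boundedness assumptions are technical, and that
a sufficiently large Lebesgue component excludes the AT property. Our main
result (Theorem~\ref{main}) is that this is false: {\em there exists an AT
automorphism with countable Lebesgue spectrum.} It is spectrally isomorphic to
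a Bernoulli shift. So the question of \cite{AL1} has a negative answer, and
even a mixing AT automorphism need not have simple spectrum or funny rank one.
The example commutes with an involution exchanging the atoms of a partition
whose spectral density is as close to $1$ in $L^1$ as we wish. It also has
functions lying in every $L^p$, $p<\infty$, whose spectral measure is exactly
Lebesgue measure. Hence in the criterion one can replace $L^\infty$ neither by
$\bigcap_{p<\infty}L^p$ for the function nor by $L^1$ for the density.

The construction starts from the parabola over a finite field, the Sidon set
behind the construction of Erd\H{o}s and Tur\'an \cite{ET}. Exponential sums
over finite fields were used by Guenais \cite{Gu} to obtain Haar components for
actions of torsion groups. That a Fourier obstruction to convolution identities
may disappear when $L^1$-errors are allowed was suggested to us by work on
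additive randomized encodings \cite{BEGI}. Reaching Lebesgue spectrum by
smoothing and controlling spectral densities along successive approximations is
an idea of de la Rue \cite{Ru}, developed in \cite{AFT}. We use no result of
these papers, nor the recent solution \cite{OA} of Banach's problem, which
concerns multiplicity one.

\medskip
\noindent{\bf Notation.} We write $\T=\R/\Z$, $m$ for Lebesgue measure on
$\T$, $e(\theta)=e^{2\pi i\theta}$ and $U\phi=\phi\circ T$. Spectral measures
are given by $\langle U^k\phi,\phi\rangle=\int e(k\theta)\,d\sigma_\phi$. The
norm of a measure is its total variation. Recall that
\begin{equation}\label{tv}
\|\sigma_\phi-\sigma_\psi\|\leq(\|\phi\|_2+\|\psi\|_2)\,\|\phi-\psi\|_2 .
\end{equation}
If $Q(\theta)=\sum Q_ke(k\theta)$ with $\sum|Q_k|<\infty$, then
$Q(U)=\sum Q_kU^k$ preserves $L^\infty(\mu)$, and
$\sigma_{Q(U)\phi}=|Q|^2\sigma_\phi$. By $\|Q\|_2$ we mean the norm in
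$L^2(m)$.

\section{A necessary analytic condition for the AT property}

The next lemma is a weighted form of the funny word condition of Dooley and
Quas \cite{DQ}. It will be important that the set $E$ can be prescribed.

\begin{lemm}\label{word}
Let $T$ be AT, let $\psi=(\psi_1,\ldots,\psi_d):X\to\C^d$ be bounded and
measurable, and let $\mu(E)>0$, $\vep>0$. There are a function $f$ vanishing
outside $E$ with $\|f\|_2\leq1$, and trigonometric polynomials $c_i$ with
$\sum_i\|c_i\|_2^2\leq1$, such that
\[
\re\Big\langle\sum_{i=1}^dc_i(U)\psi_i,f\Big\rangle\geq\|\psi\|_2-\vep.
\]
\end{lemm}
\begin{proof}
We may assume that $|\psi|\leq1$ and $\|\psi\|_2>0$. Let $0<\eta<1$. Choose a
finite partition $\{A_j\}$ into sets of positive measure with $A_1\subset E$,
and vectors $w_j\in\C^d$ such that $|w_j|\leq1$ and $|\psi-w_j|\leq\eta$ on
$A_j$. The AT property gives, after normalization, a probability density $f_0$
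and functions $F_j=\sum_k\lambda_{jk}f_0\circ T^{-k}\in K_T(f_0)$ with
\[
\sum_k\lambda_{jk}=\mu(A_j),\qquad \|F_j-\chi_{A_j}\|_1\leq\eta^3\mu(A_j).
\]
The case $j=1$ shows that some translate of $f_0$ has mass at most $\eta^3$
outside $E$. Shifting the index $k$, we may assume that $f_0$ itself does.

Put $p_k=\sum_j\lambda_{jk}$ and, when $p_k>0$,
$W_k=p_k^{-1}\sum_j\lambda_{jk}w_j$. Let $k$ and $x$ be independent random
elements with laws $(p_k)$ and $f_0\mu$. Then $T^kx$ has density
$F=\sum_jF_j$, where $\|F-1\|_1\leq\eta^3$, and
\[
\E|\psi(T^kx)-W_k|\leq\sum_j\int F_j|\psi-w_j|\,d\mu\leq\eta+2\eta^3.
\]
Consequently
\begin{equation}\label{W}
\E|W_k|^2=\|\psi\|_2^2+O(\eta),\qquad
\E\langle\psi(T^kx),W_k\rangle_{\C^d}=\|\psi\|_2^2+O(\eta).
\end{equation}
Since $F(T^kx)\geq p_kf_0(x)$, we have
\[
\P\big(p_kf_0(x)>1+\eta\big)\leq\int_{\{F>1+\eta\}}F\,d\mu
\leq\frac{1+\eta}{\eta}\|F-1\|_1\leq2\eta^2.
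\]
Let $t>0$ be the largest number with $\P(p_k\geq t)\geq\eta$. Then
$\P(p_k>t)<\eta$ and, by independence, $\P(f_0(x)>(1+\eta)/t)\leq2\eta$. So if
\[
\Lambda=\{k:0<p_k\leq t\},\qquad A=E\cap\{f_0\leq(1+\eta)/t\},
\]
then $(k,x)\in\Lambda\times A$ with probability $1-O(\eta)$. Define
\[
f=\Big(\frac t{1+\eta}\Big)^{1/2}f_0\chi_A,\qquad
c_i(\theta)=t^{-1/2}\sum_{k\in\Lambda}p_k\ov{W_{k,i}}\,e(k\theta).
\]
Then $\|f\|_2\leq1$ and $\sum_i\|c_i\|_2^2\leq\E|W_k|^2$, while
\[
\Big\langle\sum_ic_i(U)\psi_i,f\Big\rangle
=\frac{\E\big(\chi_{\Lambda\times A}(k,x)\langle\psi(T^kx),W_k\rangle_{\C^d}\big)}
{(1+\eta)^{1/2}}=\|\psi\|_2^2+O(\eta).
\]
Divide the $c_i$ by $(\E|W_k|^2)^{1/2}$. In view of \eqref{W}, the result
follows for small $\eta$.
\end{proof}

\begin{prop}\label{nec}
Let $T$ be aperiodic and AT, and let $S\in C(T)$ not be a power of $T$. Let
$\phi_1,\ldots,\phi_d\in L^\infty(\mu)$, let $Q$ be a trigonometric polynomial
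with $\|Q\|_2\leq1$, and let $\vep>0$. There are $g\in L^2(\mu)$ with
$\|g\|_2\leq1$ and $g\perp g\circ S$, and trigonometric polynomials $c_i$ with
$\sum_i\|c_i\|_2^2\leq1$, such that
\[
\re\Big\langle\sum_ic_i(U)\phi_i,g\Big\rangle\geq
\Big(\sum_i\|Q(U)\phi_i\|_2^2\Big)^{1/2}-\vep.
\]
\end{prop}
\begin{proof}
Let the frequencies of $Q$ lie in $[-N,N]$. The automorphisms $T^k$
($0<|k|\leq2N$) and $ST^k$ ($|k|\leq2N$) commute with $T$ and differ from the
identity. By ergodicity their sets of fixed points are null. Hence some set $E$
of positive measure is disjoint from its image under each of them. Apply
Lemma~\ref{word} to $E$ and $\psi_i=Q(U)\phi_i$, and put $g=Q(U)^*f$. The
functions $f\circ T^k$ and $f\circ T^k\circ S$, $|k|\leq N$, have pairwise
disjoint supports. Therefore $\|g\|_2=\|Q\|_2\|f\|_2\leq1$ and
$g\perp g\circ S$. The required inequality is that of the lemma, because $Q(U)$
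commutes with each $c_i(U)$.
\end{proof}

\section{A non-AT criterion without flatness}

\subsection{Bounded densities and SBH measures}
For $\phi\in L^2(\mu)$ put
\[
\|\phi\|_*=\sup\{\|Q(U)\phi\|_2:\ Q\text{ a trigonometric polynomial},\
\|Q\|_2\leq1\}.
\]
Taking for $|Q|^2$ the translates of the Fej\'er kernels, we see that
$\|\phi\|_*^2$ is the least $B$ such that $\sigma_\phi\leq Bm$, and is infinite
if there is no such $B$. Thus $\|\cdot\|_*$ is a norm on the linear space
\[
\mathcal D(T)=\{\phi\in L^\infty(\mu):\|\phi\|_*<\infty\},
\]
and $C(T)$ acts on this space by isometries. Any bounded function with summable
correlations belongs to $\mathcal D(T)$.

\begin{lemm}\label{sbhac}
If $\sigma$ satisfies \eqref{sbh} with some $C<\infty$, then $\sigma\leq4Cm$.
\end{lemm}
\begin{proof}
Take $n_j=j$. By convexity the signs in \eqref{sbh} may be replaced by numbers
from $[-1,1]$. They may then be replaced by complex numbers of modulus one, if
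$C$ is replaced by $4C$. So the Fej\'er means of $\sigma$ are uniformly at most
$4C+o(1)$.
\end{proof}

In particular there are no singular SBH measures, a point left undecided in
\cite{AL1}.

\subsection{The criterion}

\begin{thm}\label{noat}
Assume that an automorphism $T$ of $\xbm$ has the following properties:
\begin{enumerate}
\item[(i)] some $S\in C(T)$ is not a power of $T$;
\item[(ii)] there are $\phi\in L^\infty(\mu)$, an open arc $I\subset\T$ and
$B<\infty$ such that $0\neq\sigma_\phi|_I\leq Bm$.
\end{enumerate}
Then $T$ is not AT.
\end{thm}
\begin{proof}
Replacing $\phi$ by $Q(U)\phi$ for a suitable smooth $Q$ supported in $I$, we
may assume that $\phi\in\mathcal D(T)$ and $\|\phi\|_*=1$. Suppose that $T$ is
AT. It is then ergodic, and it is aperiodic because $\sigma_\phi$ is
continuous. Write $V\psi=\psi\circ S$.

We claim that
\begin{equation}\label{gap}
\|V\psi-\omega\psi\|_*\geq\sqrt2\,\|\psi\|_*\qquad
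(\psi\in\mathcal D(T),\ |\omega|=1).
\end{equation}
Indeed, let $\|\psi\|_*=1$. Proposition~\ref{nec} with $d=1$ gives polynomials
$c_n$ with $\|c_n\|_2\leq1$ and vectors $g_n\perp Vg_n$ in the unit ball of
$L^2(\mu)$ such that $\re\langle c_n(U)\psi,g_n\rangle\to1$. The vectors
$c_n(U)\psi$ also lie in the unit ball. Hence $\|g_n\|_2\to1$ and
$\|c_n(U)\psi-g_n\|_2\to0$, so that
\[
\|c_n(U)(V\psi-\omega\psi)\|_2=\|Vg_n-\omega g_n\|_2+o(1)\longrightarrow\sqrt2 .
\]
This proves \eqref{gap}.

Let $\rho\leq1$ be the density of $\sigma_\phi=\sigma_{V\phi}$. By the spectral
theorem there is a function $\gamma$ with $|\gamma|\leq\rho$ and
$\langle U^kV\phi,\phi\rangle=\int e(k\theta)\gamma\,dm$. If
$\|c_1\|_2^2+\|c_2\|_2^2\leq1$, then
\[
\|c_1(U)\phi+c_2(U)V\phi\|_2^2\leq\int(|c_1|^2+|c_2|^2)(\rho+|\gamma|)\,dm
\leq1+\|\gamma\|_\infty.
\]
By Proposition~\ref{nec} applied to the pair $(\phi,V\phi)$, the supremum of
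the left-hand side is at least $2$. So $\|\gamma\|_\infty=1$, and the essential
range of $\gamma$ contains a number $\omega$ of modulus one.

Put $\psi=\frac12(\phi+\ov\omega V\phi)$. Its spectral density is
$\frac12(\rho+\re\ov\omega\gamma)\geq\re\ov\omega\gamma$, whence
$\|\psi\|_*\geq1$. On the other hand
\[
\|V\psi-\omega\psi\|_*=\tfrac12\|\ov\omega V^2\phi-\omega\phi\|_*\leq1,
\]
which contradicts \eqref{gap}.
\end{proof}

\begin{rem}
Condition (ii) says exactly that $\mathcal D(T)\neq\{0\}$. The theorem contains
the criterion of \cite{AL1}, \cite{AL2} for $\Z$-actions, with an arbitrary
finite $C$ in \eqref{sbh}. Indeed, (ii) holds for
$\phi=\chi_{P_0}-\chi_{P_1}$ by Lemma~\ref{sbhac}. If we had $S=T^k$, then
$U^k\phi=-\phi$ and $\sigma_\phi$ would be discrete, so (i) holds as well.
\end{rem}

\section{Applications}

\subsection{Powers and Cartesian products}

\begin{Cor}
Assume that $\mathcal D(T)\neq\{0\}$. Then $T^k$ is not AT for $|k|\geq2$, and
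$T\times R$ is not AT for any automorphism $R$ of a non-trivial probability
space. If $T$ has a square root, for instance if it embeds in a flow, then $T$
is not AT.
\end{Cor}
\begin{proof}
Condition (ii) passes to non-zero powers and to extensions, and $T$ has
infinite order. In the three cases we take for $S$, respectively, $T$,
$T\times\mathrm{Id}$ and a square root of $T$. (If $R=\mathrm{Id}$, then
$T\times R$ is not ergodic.)
\end{proof}

\subsection{Group extensions and nil-rotations}
Let $T$ be aperiodic, let $H$ be a compact metric Abelian group and let
$\varphi:X\to H$ be measurable. Put $T_\varphi(x,h)=(Tx,h+\varphi(x))$ and
$\varphi^{(n)}=\sum_{j=0}^{n-1}\varphi\circ T^j$.

\begin{Cor}\label{ext}
If $\sum_{n\geq1}|\int\xi(\varphi^{(n)})\,d\mu|<\infty$ for some non-trivial
character $\xi$ of $H$, then $T_\varphi$ is not AT.
\end{Cor}
\begin{proof}
The function $(x,h)\mapsto\xi(h)$ has summable correlations. A non-zero
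translation of $H$ commutes with $T_\varphi$ and is not one of its powers.
\end{proof}

\begin{Cor}
None of the following systems is AT:
\begin{enumerate}
\item[(a)] the ergodic Helson--Parry two-point extensions selected in
\cite[\S4.1]{AL1}, which exist over every aperiodic ergodic automorphism;
\item[(b)] the nil-rotations on the three-dimensional Heisenberg nilmanifold;
\item[(c)] the maps $(x,y)\mapsto(x+\alpha,y+dx+g(x))$ of $\T^2$, where
$\alpha$ is irrational, $d\in\Z\setminus\{0\}$ and $g\in C^3(\T,\R)$;
\item[(d)] the extension of a Gaussian system by the cocycle $X_0$ mod $1$,
when the process $(X_n)$ has continuous spectral measure and non-negative
covariances.
\end{enumerate}
\end{Cor}
\begin{proof}
We check the hypothesis of Corollary~\ref{ext}. In (a), summability is the
property by which the cocycles are selected in \cite{AL1}.

In (b) we may assume ergodicity. As recalled in \cite[\S4.4]{AL1}, the system
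is then the extension of the rotation by $(\alpha,\beta)$, $0<\beta<1$, by
$\varphi(x,y)=\alpha\{y\}-(\{x\}+\alpha)\lfloor\{y\}+\beta\rfloor+\mathrm{const}$.
Modulo $1$, $\varphi^{(n)}$ is the sum of $-x\lfloor\{y\}+n\beta\rfloor$ and a
function of $y$. So $\int e(\varphi^{(n)})=0$ once $n\beta\geq1$.

In (c), the first derivative of $\varphi^{(n)}/n$ tends uniformly to $d$, and
its second and third derivatives are uniformly bounded. Two integrations by
parts give $\int e(\varphi^{(n)})=O(n^{-2})$.

In (d), $\int e(X_0^{(n)})=\exp(-2\pi^2\|X_0^{(n)}\|_2^2)
\leq\exp(-2\pi^2n\|X_0\|_2^2)$.
\end{proof}

For comparison, \cite{AL1} obtains the fourth power in (a), a suitable power or
special parameters in (b), products of two small perturbations of affine maps
in (c), and high powers in (d).

\subsection{Gaussian systems}

\begin{Cor}
Let $T_\sigma$ be the Gaussian system of a symmetric probability measure
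$\sigma$. If $\widehat\sigma\in\ell^p(\Z)$ for some $p<\infty$, then $T_\sigma$
is not AT.
\end{Cor}
\begin{proof}
We may take $p$ to be an integer. Choose a bounded non-zero function $F$ which
is orthogonal, for the standard normal law, to the polynomials of degree less
than $p$. These are finitely many linear conditions. Expanding $F$ in Hermite
polynomials, we get for $\phi=F(X_0)$ the bound
$|\langle U^k\phi,\phi\rangle|\leq\|\phi\|_2^2\,|\widehat\sigma(k)|^p$. So (ii)
holds. The involution $(\omega_n)\mapsto(-\omega_n)$ gives (i).
\end{proof}

This applies to the zero entropy Gaussian systems of \cite[\S4.5]{AL1}, for
which the fourth Cartesian power was shown there not to be AT.

\section{AT automorphisms with countable Lebesgue spectrum}

The construction has three steps. In a finite group we find a unimodular
function which is constant on most differences of two points of a certain set,
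although almost all of its Fourier mass sits where the Fourier transform of
that set vanishes. Using the points of the set as digits, we get a family of
toral rotations in which prescribed functions are approximated as in the AT
property and yet have nearly Lebesgue spectral measure. A category argument
then finishes the proof.

\subsection{A construction over finite fields}
For a prime $q$ and $a\in\F_q$ write $e_q(a)=e(a/q)$. Norms, scalar products
and Fourier coefficients on a finite group refer to the uniform probability. We
will use Rosenthal's inequality \cite{Ro}: for $p\geq2$ and independent
centered random variables $Z_i$,
\[
\E\Big|\sum Z_i\Big|^p\leq
C_p\Big(\big(\sum\E|Z_i|^2\big)^{p/2}+\sum\E|Z_i|^p\Big).
\]

\begin{lemm}\label{finite}
Let $q$ be an odd prime, $2\leq p<\infty$ and $\vep>0$. There exist $D\geq1$, a
map $G:\F_q^D\to\F_q$, a random vector $\kappa\in\F_q^D\times\F_q$ and
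functions $\Theta_s:\F_q^D\to\C$, $s\in\F_q\setminus\{0\}$, with the following
properties.
\begin{enumerate}
\item[(a)] If $\kappa'$ is an independent copy of $\kappa$, the law of
$\kappa-\kappa'$ is within $\vep$, in norm, of the uniform distribution on
$\Gamma=\{(y,t):t+G(y)=0\}$.
\item[(b)] $\|\Theta_s\|_2=1$, $\Theta_{-s}=\ov{\Theta_s}$ and
$\|\Theta_s-e_q(sG)\|_p<\vep$.
\item[(c)] If the character $y\mapsto e_q(\xi\cdot y)$ occurs in $\Theta_s$,
then $(\xi,s)\cdot\kappa$ is uniformly distributed on $\F_q$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $\F$ be the field with $N=q^n$ elements, let $\tau:\F\to\F_q$ be the trace,
and put $r=\lceil N/n\rceil$. The integer $n$ will be large. We work on the
$\F_q$-vector space $(\F^2)^r$, of dimension $D=2nr$, and write linear forms on
$\F^2$ as $\xi\cdot y=\tau(\xi_1y_1+\xi_2y_2)$. Put
\[
g(y_1,y_2)=\tau(y_1)\,\tau(y_2/y_1)\quad(y_1\neq0),\qquad g(0,y_2)=0,
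\]
and $G(y^1,\ldots,y^r)=\sum_ig(y^i)$. With $x_1,\ldots,x_r$ independent and
uniform on $\F$, let
\[
\kappa=\Big((x_1,x_1^2),\ldots,(x_r,x_r^2),\ -\sum_i\tau(x_i)^2\Big).
\]
The map $(x,x')\mapsto y=(x-x',x^2-x'^2)$ is a bijection from $\{x\neq x'\}$
onto $\{y_1\neq0\}$, and $g(y)=\tau(x)^2-\tau(x')^2$. So the two distributions
in (a) agree at every point of $\Gamma$ for which all $y^i_1$ are non-zero.
Their distance is at most $2r/N$, which tends to zero as $n\to\infty$.

Fix $s\neq0$, put $\psi_s=e_q(sg)$, and consider
\[
Z_s=\{\xi\in\F^2:\ \xi_2\neq0,\ s\tau(1/\xi_2)=1,\ \tau(\xi_1/\xi_2)\neq0\}.
\]
We have $Z_{-s}=-Z_s$ and $|Z_s|=\beta N^2$, where $\beta=(q-1)/q^2$ does not
depend on $n$. Let $\xi\in Z_s$ and $v=1/\xi_2$. We need two facts.

First, the function $P(x)=\tau(\xi_1x+\xi_2x^2)-s\tau(x)^2$ satisfies
\[
P(x+cv)=P(x)+c\,\tau(\xi_1v)\qquad(c\in\F_q),
\]
because both $\tau(\xi_2x^2)$ and $s\tau(x)^2$ increase by
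$2c\tau(x)+c^2\tau(v)$. As $\tau(\xi_1v)\neq0$, it follows that
\begin{equation}\label{hole}
\xi\cdot(x,x^2)-s\tau(x)^2\ \text{ is uniform on $\F_q$ when $x$ is uniform on
$\F$.}
\end{equation}

Second, in $\widehat\psi_s(\xi)=N^{-2}\sum_ye_q(sg(y)-\xi\cdot y)$ the sum over
$y_2$ vanishes unless $y_1\neq0$ and $s\tau(y_1)/y_1=\xi_2$. This condition
means that $y_1=cv$ with $c\in\F_q\setminus\{0\}$. Hence
\begin{equation}\label{coef}
\widehat\psi_s(\xi)=\frac1N\sum_{c\neq0}e_q(-c\,\tau(\xi_1v))=-\frac1N.
\end{equation}

Now set $\eta_s(y)=-(\beta N)^{-1}\sum_{\xi\in Z_s}e_q(\xi\cdot y)$. By
\eqref{coef}, $\langle\eta_s,\psi_s\rangle=1$. Moreover
$\|\eta_s\|_2^2=1/\beta$ and $\|\eta_s\|_\infty\leq N$. Define
\[
\Theta_s(y^1,\ldots,y^r)=\frac1r\sum_{i=1}^r\eta_s(y^i)\prod_{j\neq i}\psi_s(y^j).
\]
Then $\Theta_{-s}=\ov{\Theta_s}$. Every frequency $\xi=(\xi^1,\ldots,\xi^r)$ of
$\Theta_s$ has some $\xi^i\in Z_s$. Thus $(\xi,s)\cdot\kappa$ is a sum of $r$
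independent terms, one of which is uniform by \eqref{hole}. This is (c).

Finally, $\Theta_se_q(-sG)-1$ is the average of the $r$ independent centered
variables $(\eta_s\ov{\psi_s})(y^i)-1$. They are bounded by $2N$ and have
variance at most $1/\beta$. By Rosenthal's inequality,
\[
\|\Theta_s-e_q(sG)\|_p^p\leq
C_p\big((\beta r)^{-p/2}+\beta^{-1}r^{1-p}(2N)^{p-2}\big).
\]
This tends to zero, since $r^{1-p}N^{p-2}\leq n^{p-1}q^{-n}$. Dividing
$\Theta_s$ by its $L^2$-norm, which tends to $1$, we obtain (b) for large $n$.
\end{proof}

\subsection{Toral rotations with random digits}
The system built in this subsection is not ergodic.

\begin{prop}\label{torus}
Let $2\leq p<\infty$ and $\vep>0$. Let $\mathcal H\subset L^1_+(\T)$ be finite,
and let $\mathcal E\subset L^p(\T)$ be a finite-dimensional space of real
functions of mean zero, invariant under translation by $\frac12$. There exist
\begin{itemize}
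\item a system $(Y,\nu,R)$ and an involution $J\in C(R)$,
\item a Borel map $w:Y\to\T$ with law $m$ such that $w\circ J=w+\frac12$,
\item a bounded function $f\geq0$ on $Y$,
\item a linear map $\Phi\mapsto\Phi^\sharp$ from $\mathcal E$ to bounded real
functions of mean zero on $Y$,
\end{itemize}
such that for all $H\in\mathcal H$ and $\Phi,\Psi\in\mathcal E$:
\begin{enumerate}
\item[(a)] $\dist_{L^1}(H\circ w,K_R(f))<\vep$;
\item[(b)] $\|\Phi^\sharp-\Phi\circ w\|_p\leq\vep\|\Phi\|_2$ and
$\Phi^\sharp\circ J=\Phi(\cdot+\frac12)^\sharp$;
\item[(c)] $\langle\Phi^\sharp,\Psi^\sharp\rangle=\langle\Phi,\Psi\rangle$, and
$\langle\Phi^\sharp\circ R^k,\Psi^\sharp\rangle=0$ for $k\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
Split $\mathcal E$ into the two eigenspaces of the translation by $\frac12$.
Take Fej\'er means of an orthonormal basis of each, and orthonormalize them.
This gives an $L^2$-isometry from $\mathcal E$ into the real trigonometric
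polynomials of mean zero, which commutes with the translation and is as close
to the identity in $L^p$ as we like. So we may assume that $\mathcal E$
consists of trigonometric polynomials.

Choose an odd prime $q$ greater than their degrees, and so large that each
$H\in\mathcal H$ is within $\vep/2$ in $L^1$ of a non-negative function
constant on the intervals $I_a=[a/q,(a+1)/q)$. Apply Lemma~\ref{finite} with a
number $\vep'$, to be taken small in terms of $q$, $\vep$ and $\mathcal H$. We
identify $\F_q$ with $\{0,\ldots,q-1\}$. For a point $z$ of a torus, $[z]$
denotes the vector of the first base $q$ digits of its coordinates.

\smallskip
{\em The system.} Take an integer $L\geq2$ with $2(D+1)q^{1-L}<\vep'$. Let
$\varrho$ be the law of
\[
\alpha=\sum_{i\geq1}\alpha_iq^{-i}\in\T^{D+1},
\]
where the digits $\alpha_i\in\F_q^{D+1}$ are independent, $\alpha_{1+jL}$ is
distributed as $\kappa+(0,j\bmod q)$ for $j\geq0$, and all other digits are
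uniform. Let $Y=\T^{D+1}\times\T^{D+1}$, let $\nu$ be the product of $\varrho$
and Haar measure, and put
\[
R(\alpha,z)=(\alpha,z+\alpha).
\]
Write $z=(y,t)\in\T^D\times\T$. Let $J$ add $\frac12$ to $t$, and define
\[
w(\alpha,z)=t+\frac{G([y])}q,\qquad
v_s(\alpha,z)=e(st)\,\Theta_{s\bmod q}([y])\quad(0<|s|<q).
\]
Then $v_{-s}=\ov{v_s}$, $v_s\circ J=(-1)^sv_s$ and $\|v_s-e(sw)\|_p<\vep'$. So
$\Phi^\sharp=\sum_s\widehat\Phi(s)v_s$ is real, bounded and of mean zero, and
it satisfies (b) if $\sqrt{2q}\,\vep'\leq\vep$.

\smallskip
{\em Proof of} (c). It suffices to show that the functions $v_s\circ R^k$ are
orthonormal. For distinct $s$ they have distinct frequencies in $t$, and each
has norm one. For fixed $s$, expansion in the variable $z$ gives
\[
\langle v_s\circ R^k,v_s\rangle=\sum_{\zeta\in\Z^{D+1}}|\widehat v_s(\zeta)|^2
\int e(k\,\zeta\cdot\alpha)\,d\varrho(\alpha).
\]
Under the translation by $a/q$, $a\in\Z^D$, the function
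$y\mapsto e_q(\xi\cdot[y])$ is multiplied by $e_q(\xi\cdot a)$. So all its
frequencies are congruent to $\xi$ modulo $q$. Thus, if
$\widehat v_s(\zeta)\neq0$, then $\zeta\equiv(\xi,s)$ for some frequency $\xi$
of $\Theta_{s\bmod q}$. It follows that $\zeta\cdot\alpha_i$ is uniform modulo
$q$ for every $i$. For $i=1+jL$ this is Lemma~\ref{finite}(c), and for the
other digits it holds because $q\nmid s$. Given $k\neq0$, write $k=q^{i-1}k'$
with $q\nmid k'$. By independence of the digits,
$\int e(k\,\zeta\cdot\alpha)\,d\varrho$ contains the factor
$\E\,e_q(k'\zeta\cdot\alpha_i)=0$. This proves (c).

\smallskip
{\em Proof of} (a). Let $\kappa'$ be distributed as $\kappa$, let $\upsilon$ be
uniform on $[0,q^{-L})^{D+1}$, and take $\kappa',\upsilon,\alpha$ independent.
Let $f(\alpha,z)=f(z)$ be the density of $-\kappa'/q+\upsilon$ on $\T^{D+1}$.
Fix $a\in\{0,\ldots,q-1\}$ and put $k_l=q^{(a+lq)L}$. The sequence
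$(k_l\alpha)_{l\geq0}$ is stationary and ergodic, being a factor of an i.i.d.\
sequence of blocks of $qL$ digits. Apply the ergodic theorem for each $z$, and
then bounded convergence. We find that
\[
\frac1M\sum_{l=0}^{M-1}f\circ R^{-k_l}(\alpha,z)
=\frac1M\sum_{l=0}^{M-1}f(z-k_l\alpha)\longrightarrow f_a(z)
\quad\text{in }L^1(\nu),
\]
where $f_a$ is the density of $k_0\alpha-\kappa'/q+\upsilon$.

The digits of $k_0\alpha$ in positions $2,\ldots,L$ combine with $\upsilon$ to
a variable $\upsilon'$ which is uniform on $[0,1/q)^{D+1}$. So $f_a$ is the
density of a sum of three independent terms
\[
\frac{\kappa-\kappa'+(0,a)}q+\upsilon'+\upsilon'',\qquad
\upsilon''\in[0,q^{-L}]^{D+1}.
\]
Omitting $\upsilon''$ changes the density by at most $2(D+1)q^{1-L}<\vep'$ in
$L^1$. Also, $w\in I_a$ if and only if $[z]\in\Gamma+(0,a)$.
Lemma~\ref{finite}(a) therefore gives
\[
\|f_a-q\,\chi_{I_a}\circ w\|_1\leq2\vep'.
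\]
Each $f_a$ lies in the closure of $K_R(f)$, so (a) holds if $\vep'$ is small
enough.
\end{proof}

\subsection{A category argument}
Let $\Omega=\big((\R\times\{-1,1\})^{\N}\big)^{\Z}$, where
$\N=\{1,2,\ldots\}$. From now on $T$ is the shift on $\Omega$ and
$S\omega=-\omega$. Denote by $(u_i,b_i)_{i\in\N}$ the coordinates of
$\omega_0$. A {\em test function} is a bounded real Lipschitz function of
finitely many of the variables $u_i\circ T^k$, $b_i\circ T^k$.

Fix a sequence $(\phi_j)$ of non-negative test functions which, for every
probability $\mu$ on $\Omega$, is dense in $L^1_+(\mu)$ and spans a dense
subspace of $L^2(\mu)$. It suffices to take, for each finite set of variables,
a countable uniformly dense family of non-negative compactly supported
Lipschitz functions. Allowing repetitions, we may assume that $\phi_j$ involves
only indices $i\leq j$. Put $\phi_j^\mu=\phi_j-\int\phi_j\,d\mu$.

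Let $\mathcal M$ be the set of probability measures $\mu$ on $\Omega$,
invariant under $T$ and $S$, such that
\begin{enumerate}
\item[(M1)] the functions $u_i\circ T^k$ ($i\in\N$, $k\in\Z$) belong to every
$L^p(\mu)$, $p<\infty$, and are orthonormal;
\item[(M2)] each $\phi_j^\mu$ has an absolutely continuous spectral measure.
\end{enumerate}
We denote the density in (M2) by $\rho_j^\mu$. By (M2) the spectrum on
$L^2_0(\mu)$ is absolutely continuous. The $u_i$ have mean zero by symmetry, so
by (M1) the multiplicity is infinite $m$-almost everywhere. Thus {\em every
$\mu\in\mathcal M$ gives a system with countable Lebesgue spectrum.}

We give $\mathcal M$ the topology induced by the map
\[
\mu\longmapsto\Big(\mu,\ \big(\textstyle\int|u_i|^pd\mu\big)_{i,p\in\N},\
(\rho^\mu_j)_{j\in\N}\Big)
\in\mathrm{Prob}(\Omega)\times\R^{\N\times\N}\times L^1(\T)^{\N},
\]
with the weak topology on $\mathrm{Prob}(\Omega)$ and the norm topology on
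$L^1(\T)$. The image is closed. Indeed, along a convergent sequence each moment
is bounded, so the moments and the relations (M1) pass to the weak limit by
uniform integrability. The correlations of $\phi_j$ also pass to the limit, and
they identify the limit of the densities. So $\mathcal M$ is a Polish space. It
contains the measure $\mu_0$ under which the $b_i\circ T^k$ are independent
fair signs and $u_i=b_i$.

\begin{prop}\label{generic}
The measures $\mu\in\mathcal M$ for which $(\Omega,\mu,T)$ is AT form a dense
$G_\delta$ subset of $\mathcal M$.
\end{prop}
\begin{proof}
Let $\mathcal U_n$ be the set of $\mu\in\mathcal M$ for which some
$f\in L^1_+(\mu)$ satisfies
\[
\dist_{L^1(\mu)}(\phi_j,K_T(f))<1/n\qquad(j\leq n).
\]
These sets decrease, and their intersection is the set of AT measures. We may
always take $f$ to be a test function, so $\mathcal U_n$ is open. By Baire's
theorem it remains to show that $\mathcal U_n$ meets every neighbourhood of a
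given $\mu\in\mathcal M$.

Increasing $n$, we may assume that $n\geq2$ and that the neighbourhood
restricts only the law of the process $(u_i\circ T^k,b_i\circ T^k)_{i\leq n,\,
k\in\Z}$, the moments with $i,p\leq n$, and the densities with $j\leq n$. We
will construct $\mu_\ell\in\mathcal M$ for which these data converge to those
of $\mu$ as $\ell\to\infty$, and which lie in $\mathcal U_n$ for large $\ell$.

\smallskip
{\em Step 1: a tower of height $\ell$.} Choose a Borel map $h:\T\to\Omega$ with
law $\mu$ such that $h(t+\frac12)=Sh(t)$. To get one, send normalized Lebesgue
measure on $[0,\frac12)$ to $\mu$ and extend by this formula. Put
$\mathcal F=\{u_1,\ldots,u_n,\phi_1^\mu,\ldots,\phi_n^\mu\}$. Apply
Proposition~\ref{torus} with $p=n$, $\vep=1/\ell$,
\[
\mathcal H=\{\phi_j\circ T^a\circ h:\ j\leq n,\ 0\leq a<\ell\},
\]
and with $\mathcal E$ spanned by the functions $\phi\circ T^a\circ h$
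($\phi\in\mathcal F$, $0\leq a<\ell$) and their translates by $\frac12$.

Let $\ov Y=Y\times\{0,\ldots,\ell-1\}$, with the product $\ov\nu$ of $\nu$ and
the uniform probability. Let $\ov R(y,a)=(y,a+1)$ for $a<\ell-1$, and
$\ov R(y,\ell-1)=(Ry,0)$. The involution $J$ acts on the first coordinate. For
$\phi\in\mathcal F$ define
\[
\pi(y,a)=T^ah(w(y)),\qquad
\phi^\sharp(y,a)=(\phi\circ T^a\circ h)^\sharp(y).
\]
Then $\pi$ has law $\mu$, $\pi\circ J=S\circ\pi$, and
$\pi\circ\ov R=T\circ\pi$ outside the top level. The functions $\phi^\sharp$
are bounded and of mean zero, and $u_i^\sharp\circ J=-u_i^\sharp$. By parts (b)
and (c) of the proposition, for $\phi,\psi\in\mathcal F$,
\begin{gather}
\|\phi^\sharp-\phi\circ\pi\|_n\leq\|\phi\|_2/\ell,\label{close}\\
\langle\phi^\sharp\circ\ov R^k,\psi^\sharp\rangle
=(1-|k|/\ell)_+\,\langle\phi\circ T^k,\psi\rangle_{L^2(\mu)}.\label{fejer}
\end{gather}
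Let $\ov f$ be equal to $f$ on level $0$ and to zero elsewhere. Then
$\ov f\circ\ov R^{k\ell-a}$ equals $f\circ R^k$ on level $a$ and vanishes on
the other levels. Applying part (a) on each level, we get finitely many
$\lambda_{jk}\geq0$ with
\begin{equation}\label{cone}
\Big\|\phi_j\circ\pi-\sum_k\lambda_{jk}\,\ov f\circ\ov R^k\Big\|_1<\frac1\ell
\qquad(j\leq n).
\end{equation}

\smallskip
{\em Step 2: rare resampling.} Let $(x_k)_{k\in\Z}$ be the stationary Markov
chain on $\ov Y$ in which $x_{k+1}=\ov Rx_k$ with probability $1-\delta$, and
otherwise $x_{k+1}$ is a fresh sample from $\ov\nu$. We have
$\P(x_k\neq\ov R^kx_0)\leq|k|\delta$. As $\ov f$ is bounded, \eqref{cone}
allows us to fix $0<\delta\leq1/\ell$ so small that
\begin{equation}\label{cone2}
\E\Big|\phi_j(\pi x_0)-\sum_k\lambda_{jk}\ov f(x_k)\Big|<\frac2\ell
\qquad(j\leq n).
\end{equation}
By \eqref{fejer}, for $\phi,\psi\in\mathcal F$,
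\begin{equation}\label{corr}
\E\,\phi^\sharp(x_k)\psi^\sharp(x_0)
=(1-\delta)^{|k|}(1-|k|/\ell)_+\,\langle\phi\circ T^k,\psi\rangle_{L^2(\mu)}.
\end{equation}

Take a Borel injection $c=(c_i)_{i>n}$ of $\ov Y$ into the space of sequences
of signs such that $c\circ J=-c$. For this, map $\{w\in[0,\frac12)\}$
injectively to sequences beginning with $1$, and extend by symmetry. Let
$\epsilon_{i,k}$ be independent fair signs, independent of the chain. Define a
random point $\omega\in\Omega$ by
\[
(u_i,b_i)(T^k\omega)=
\begin{cases}
\big(u_i^\sharp(x_k),\ b_i(\pi x_k)\big)&\text{if }i\leq n,\\
\big(\epsilon_{i,k},\ c_i(x_k)\big)&\text{if }i>n,
\end{cases}
\]
and let $\mu_\ell$ be its law.

This law is invariant under $T$ and $S$. Condition (M1) follows from
\eqref{corr}, since the new coordinates $u_i$ are bounded. Conditionally on a
resampling taking place between two disjoint time windows, the corresponding
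parts of $\omega$ are independent and have their stationary laws. So the
covariances of every test function decay exponentially, and (M2) holds. Thus
$\mu_\ell\in\mathcal M$.

\smallskip
{\em Step 3: the limit $\ell\to\infty$.} For fixed $k$ we have
$\pi x_k=T^k\pi x_0$ with probability at least $1-2|k|/\ell$. Together with
\eqref{close} this shows that
\begin{equation}\label{couple}
\E|\phi(\omega)-\phi(\pi x_0)|^2\longrightarrow0
\end{equation}
for every test function $\phi$ involving only indices $i\leq n$. Since
$\pi x_0$ has law $\mu$, the required weak convergence follows. The moments
with $i,p\leq n$ converge by \eqref{close}.

Let $j\leq n$. By \eqref{close} and \eqref{couple}, the $L^2$-distance between
$\phi_j^{\mu_\ell}(\omega)$ and $(\phi_j^\mu)^\sharp(x_0)$ tends to zero. By
\eqref{corr}, the spectral density of the latter variable is the convolution of
$\rho_j^\mu$ with the Fej\'er kernel of order $\ell$ and the Poisson kernel of
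radius $1-\delta$. This convolution tends to $\rho_j^\mu$ in $L^1(\T)$. Hence
$\|\rho_j^{\mu_\ell}-\rho_j^\mu\|_1\to0$, by \eqref{tv}.

Finally, $c$ is injective, so there is a bounded Borel function $f'\geq0$ on
$\Omega$ with $f'(T^k\omega)=\ov f(x_k)$ for all $k$. By \eqref{cone2} and
\eqref{couple},
\[
\dist_{L^1(\mu_\ell)}(\phi_j,K_T(f'))\longrightarrow0\qquad(j\leq n).
\]
So $\mu_\ell\in\mathcal U_n$ for large $\ell$, and the proof is complete.
\end{proof}

\begin{thm}\label{main}
There exists an AT automorphism $T$ of a standard probability space with
countable Lebesgue spectrum. Given $\vep>0$, it can be chosen together with an
involution $S\in C(T)$ so that
\begin{enumerate}
\item[(a)] there is a partition $\{P_0,P_1\}$ with $SP_0=P_1$ and
$\|\sigma_{\chi_{P_0}-\chi_{P_1}}-m\|<\vep$;
\item[(b)] there are real functions $u_1,u_2,\ldots\in\bigcap_{p<\infty}L^p$
with $u_i\circ S=-u_i$ such that the family $(u_i\circ T^k)_{i\in\N,\,k\in\Z}$
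is orthonormal.
\end{enumerate}
\end{thm}
\begin{proof}
The function $\mu\mapsto\int|u_1-b_1|^2d\mu$ is continuous on $\mathcal M$, by
uniform integrability, and it vanishes at $\mu_0$. By
Proposition~\ref{generic} there is an AT measure $\mu\in\mathcal M$ with
$\|u_1-b_1\|_{L^2(\mu)}<\vep/2$. The system $(\Omega,\mu,T)$ has countable
Lebesgue spectrum, and (b) is (M1). For (a), take $P_0=\{b_1=1\}$ and use
\eqref{tv} together with $\sigma_{u_1}=m$.
\end{proof}

\begin{rem}
The involution $S$ is not a power of $T$, so Theorem~\ref{noat} gives
$\mathcal D(T)=\{0\}$. Thus the spectral density of a bounded function of mean
zero is essentially unbounded on every arc on which it does not vanish almost
everywhere. This applies in particular to the density in (a).
\end{rem}

The following points are not settled here.

\medskip
\noindent{\bf Questions.} Can assumption (i) be removed from
Theorem~\ref{noat}? Does that theorem remain true for densities in $L^p$, for
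some $1<p<\infty$? Can an AT automorphism have Lebesgue spectrum of finite
multiplicity greater than one?

\begin{thebibliography}{99}
\bibitem{AFT} F. Abdedou, B. Fayad, J.-P. Thouvenot, {\em Inducing countable
Lebesgue spectrum}, arXiv:2409.00396.

\bibitem{BEGI} N. Bitansky, S. Erabelli, R. Garg, Y. Ishai, {\em Shuffling is
universal: statistical additive randomized encodings for all functions},
preprint, 2025.

\bibitem{CW} A. Connes, E. J. Woods, {\em Approximately transitive flows and
ITPFI factors}, Ergodic Theory Dynam. Systems {\bf 5} (1985), 203--236.

\bibitem{Da} A. I. Danilenko, {\em A survey on spectral multiplicities of
ergodic actions}, arXiv:1104.1961.

\bibitem{DQ} A. Dooley, A. Quas, {\em Approximate transitivity for zero-entropy
systems}, Ergodic Theory Dynam. Systems {\bf 25} (2005), 443--453.

\bibitem{AL1} E. H. El Abdalaoui, M. Lema\'nczyk, {\em Approximate transitivity
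property and Lebesgue spectrum}, arXiv:0903.0503.

\bibitem{AL2} E. H. El Abdalaoui, M. Lema\'nczyk, {\em Approximately transitive
dynamical systems and simple spectrum}, arXiv:1004.0940.

\bibitem{ET} P. Erd\H{o}s, P. Tur\'an, {\em On a problem of Sidon in additive
number theory, and on some related problems}, J. London Math. Soc. {\bf 16}
(1941), 212--215.

\bibitem{Gu} M. Guenais, {\em Morse cocycles and simple Lebesgue spectrum},
Ergodic Theory Dynam. Systems {\bf 19} (1999), 437--446.

\bibitem{HR} J. M. Hawkins, E. A. Robinson, Jr., {\em Approximately transitive
(2) flows and transformations have simple spectrum}, in: Dynamical Systems,
Lecture Notes in Math. {\bf 1342}, Springer, 1988.

\bibitem{Ki} J. King, {\em The commutant is the weak closure of the powers, for
rank-1 transformations}, Ergodic Theory Dynam. Systems {\bf 6} (1986),
363--384.

\bibitem{Mu} R.-B. Munteanu, {\em Entropy of AT$(n)$ systems}, arXiv:1412.2038.

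\bibitem{OA} OpenAI, {\em A smooth three-torus diffeomorphism with simple
Lebesgue spectrum}, preprint, September 2026, github.com/openai/math.

\bibitem{Ro} H. P. Rosenthal, {\em On the subspaces of $L^p$ $(p>2)$ spanned by
sequences of independent random variables}, Israel J. Math. {\bf 8} (1970),
273--303.

\bibitem{Ru} T. de la Rue, {\em L'ergodicit\'e induit un type spectral maximal
\'equivalent \`a la mesure de Lebesgue}, Ann. Inst. H. Poincar\'e Probab.
Statist. {\bf 34} (1998), 249--263.
\end{thebibliography}

\end{document}
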